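\documentclass{amsart}

\usepackage[a4paper,centering,textwidth=145mm,textheight=195mm]{geometry}
\usepackage{amssymb}

\newcommand{\bil}[1]{{\langle{#1}\rangle}}
\newcommand{\bpf}[1]{{\langle\!\langle{#1}\rangle\!\rangle}}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}(2)}
\newcommand{\Fb}{\overline{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\PGSp}{\mathbf{PGSp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\DeclareMathOperator{\Symd}{Symd}
\DeclareMathOperator{\Nrp}{Nrp}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{prop}{Proposition}[section]
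\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\title[Decomposability and discriminants in degree $8$]{Decomposability and discriminants of algebras of degree $8$ and exponent $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a central simple algebra of degree~$8$ and exponent~$2$ over an arbitrary field is a tensor product of three quaternion algebras if and only if its invariant $\Delta$ vanishes. This invariant is due to Garibaldi--Parimala--Tignol in characteristic different from~$2$ and to Qu\'eguiner-Mathieu--Tignol in characteristic~$2$. More generally, the discriminant Pfister forms of the symplectic involutions on the algebra are exactly the $3$-fold Pfister forms that represent $\Delta$. It follows that decomposability descends from extensions of odd degree, and that the algebra is indecomposable if and only if its Severi--Brauer variety has torsion in $\CH^2$. The key step is a cohomological description of the values of the Pfaffian norm, obtained from a twisted flag variety of type $E_7$.
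\end{abstract}

\maketitle

Let $A$ be a central simple algebra of degree~$8$ and exponent~$2$ over a field $F$. Examples of Amitsur--Rowen--Tignol~\cite{ART}, and of Rowen~\cite{Rowen} in characteristic~$2$, show that $A$ need not be a tensor product of quaternion algebras. An obstruction $\Delta(A)$ to such a decomposition was introduced by Garibaldi--Parimala--Tignol~\cite[\S11]{GPT} in characteristic different from~$2$, and recently by Qu\'eguiner-Mathieu--Tignol~\cite{QT} in characteristic~$2$. We show here that there is no other obstruction: \emph{over every field, $A$ is a tensor product of three quaternion algebras if and only if $\Delta(A)=0$.}

The invariant was known to detect indecomposability in some particular cases. It is nonzero for the generic algebra~\cite[\S4a]{MNZ}, and it decides the question for certain algebras over $F(t)$ built from an algebra over $F$ and one of its quadratic subfields, see Barry~\cite{Barry} and~\cite[Th.~5.1]{QT}. For an arbitrary indecomposable algebra, the introduction of~\cite{QT} records that the nonvanishing of $\Delta$ is unknown. The related invariants studied in~\cite{Barry}, \cite{BaCL}, \cite{LL} and~\cite[\S\S3--4]{QT} do give necessary and sufficient conditions, but for decompositions adapted to a subfield chosen in advance.

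The difficulty is the following. The equation $\Delta(A)=0$ says that the discriminant of a symplectic involution $\sigma$ on $A$ has the form $(\lambda)\cup[A]$ for some $\lambda\in F^\times$. A change of involution modifies the discriminant by $(\Nrp_\sigma(w))\cup[A]$, where $\Nrp_\sigma$ is the Pfaffian norm, a quartic form in $28$ variables. One therefore has to know which scalars this form represents. In Section~\ref{sec:main} we state a complete answer modulo squares (Theorem~\ref{thm:values}). We deduce from it the decomposability criterion, together with the list of all the discriminants that occur on a given algebra (Theorem~\ref{thm:main}).

Sections~\ref{sec:variety} and~\ref{sec:rost} contain the proof in characteristic zero. To $\sigma$ and $\lambda$ we attach a torsor under the split simply connected group of type $E_7$. We show that a rational point on the corresponding twisted form of $E_7/P_7$ produces an element of Pfaffian norm $\lambda$ modulo squares (Proposition~\ref{prop:point}), and we compute the Rost invariant of the torsor (Proposition~\ref{prop:rost}). The rational point is then supplied by a theorem of Garibaldi--Petrov--Semenov~\cite{GPS}. For the decomposability criterion alone, it is enough to know that the Rost invariant has trivial kernel, as proved by Garibaldi~\cite{Gar} and Chernousov~\cite{Ch}.

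Exceptional groups have been used in this context before. The discriminant is related to the Rost invariant of $E_6$ in~\cite[\S5]{GPT}, and Bermudez--Ruozzi~\cite[\S4]{BR} observed that the indecomposable degree~$3$ invariant of $\SL_8/\mu_2$ is a restriction of the Rost invariant of $E_7$. The device of combining the theorem of~\cite{GPS} with a dense orbit on $E_7/P_7$ appears in the work of Geldhauser--Petrov on the Tits construction of groups of type $E_6$, see~\cite[Th.~3.3]{GP}.

Section~\ref{sec:lift} treats positive characteristic, including characteristic~$2$, by lifting to a complete discrete valuation ring. Two applications are given in Section~\ref{sec:appl}. First, an indecomposable algebra of degree~$8$ and exponent~$2$ remains indecomposable over every extension of odd degree (Theorem~\ref{thm:odd}). Second, Karpenko's sufficient condition for indecomposability~\cite{Karp}, namely the presence of torsion in $\CH^2$ of the Severi--Brauer variety, is also necessary for these algebras (Theorem~\ref{thm:chow}).

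\subsection*{Notation}

The field $F$ has arbitrary characteristic unless otherwise stated. We follow~\cite{EKM} for quadratic forms and~\cite{BoI} for involutions. Thus $I^n_q(F)$ is the $n$-th term of the fundamental filtration of the quadratic Witt group $I_q(F)$, and $\bpf\lambda=\bil{1,-\lambda}$. A bar denotes the class of a form in the group $\overline I^3_q(F)=I^3_q(F)/I^4_q(F)$, which is killed by~$2$. A \emph{symbol} in $\overline I^3_q(F)$ is the class of a $3$-fold quadratic Pfister form, possibly hyperbolic. By the Arason--Pfister Hauptsatz, the symbol determines the Pfister form up to isometry.

If $2[A]=0$ in $\Br(F)$, we let $q_A\in I^2_q(F)$ be a form with Clifford invariant $[A]$. By the theorems of Merkurjev and Sah, $[A]$ is a sum of classes of quaternion algebras, and $q_A$ exists and is unique modulo $I^3_q(F)$. Hence $\lambda\mapsto\overline{\bpf\lambda q_A}$ is a homomorphism $F^\times/F^{\times2}\to\overline I^3_q(F)$ that depends only on $A$.

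For a symplectic involution $\sigma$ on $A$, put $\Symd(\sigma)=\{a+\sigma(a)\mid a\in A\}$. The \emph{Pfaffian norm} $\Nrp_\sigma$ is the polynomial function on $\Symd(\sigma)$ determined by $\Nrp_\sigma^2=\Nrd_A$ and $\Nrp_\sigma(1)=1$. The symplectic involutions on $A$ are the maps $\sigma'=\Int(u)\circ\sigma$ with $u$ a unit in $\Symd(\sigma)$, and $\Symd(\sigma')=u\Symd(\sigma)$, see~\cite[(2.7)]{BoI}. Moreover,
\begin{equation}\label{eq:mult}
  \Nrp_{\sigma'}(uw)=\Nrp_\sigma(u)\Nrp_\sigma(w)\qquad\text{for $w\in\Symd(\sigma)$,}
\end{equation}
because the two sides are polynomials in $w$ that have the same square and take the value $1$ at $u^{-1}$.

An algebra $A$ of degree~$8$ with $2[A]=0$ is called \emph{decomposable} if it is a tensor product of three quaternion algebras. By Albert's theorem~\cite[(16.1)]{BoI}, this holds as soon as $A$ has a nontrivial tensor decomposition. An involution on $A$ is \emph{decomposable} if the three factors can be chosen stable under it.

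\section{Discriminants and Pfaffian norms}
\label{sec:main}

From now on, $A$ denotes a central simple $F$-algebra of degree~$8$ with $2[A]=0$, and $\sigma$ is a symplectic involution on $A$.

The \emph{discriminant Pfister form} $\pi(\sigma)$ is constructed in every characteristic by Becher--Grenier-Boley--Tignol~\cite[\S7]{BGBT}, as follows. The space $\Symd(\sigma)$ contains a biquadratic \'etale $F$-algebra $L$. Let $\alpha\neq1$ be an element of its Galois group, $K\subset L$ the subalgebra fixed under $\alpha$, and $t\colon K\to F$ a linear form with kernel $F$. The elements of
\[
  W=\{w\in\Symd(\sigma)\mid w\ell=\alpha(\ell)w\text{ for all $\ell\in L$}\}
\]
have their squares in $K$, and $\pi(\sigma)$ is the $3$-fold Pfister form similar to the quadratic form
\begin{equation}\label{eq:defpi}
  W\to F,\qquad w\mapsto t(w^2).
\end{equation}
It is independent of all the choices and commutes with scalar extension. We need two of its properties:
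\begin{enumerate}
\item[(D1)] $\pi(\sigma)$ is hyperbolic if and only if $\sigma$ is decomposable.
\item[(D2)] For every unit $w\in\Symd(\sigma)$,
\[
  \overline{\pi(\Int(w)\circ\sigma)}=\overline{\pi(\sigma)}+\overline{\bpf{\Nrp_\sigma(w)}q_A}.
\]
\end{enumerate}
Property (D1) is the main theorem of~\cite{BGBT}, first proved in~\cite{GPT} in characteristic different from~$2$. Property (D2) is~\cite[Th.~1.2]{QT} in characteristic~$2$. In the other characteristics it is proved in~\cite[\S\S1--2]{GPT} for the cohomological discriminant, which is identified with the Arason invariant of $\pi(\sigma)$ in the last section of~\cite{BGBT}. By (D2), the coset
\[
  \Delta(A)=\overline{\pi(\sigma)}+\overline{\bpf{F^\times}q_A}\in\overline I^3_q(F)/\overline{\bpf{F^\times}q_A}
\]
does not depend on $\sigma$.

\begin{thm}\label{thm:values}
  For $\lambda\in F^\times$, the following are equivalent:
  \begin{enumerate}
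  \item[(i)] $\overline{\pi(\sigma)}+\overline{\bpf\lambda q_A}$ is a symbol;
  \item[(ii)] there exists a unit $w\in\Symd(\sigma)$ such that $\Nrp_\sigma(w)\in\lambda F^{\times2}$.
  \end{enumerate}
\end{thm}

The implication (ii)~$\Rightarrow$~(i) is immediate from (D2). The converse is proved in Proposition~\ref{prop:nondiv} when $A$ is not a division algebra, at the end of Section~\ref{sec:rost} in characteristic zero, and in Section~\ref{sec:lift} in the remaining case. Let us first derive the main result.

\begin{thm}\label{thm:main}
  Let $A$ be a central simple algebra of degree~$8$ with $2[A]=0$ over an arbitrary field $F$.
  \begin{enumerate}
  \item[(a)] A $3$-fold quadratic Pfister form $\rho$ is the discriminant Pfister form of a symplectic involution on $A$ if and only if $\overline\rho$ lies in the coset $\Delta(A)$.
  \item[(b)] The algebra $A$ is a tensor product of three quaternion algebras if and only if $\Delta(A)=0$.
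  \end{enumerate}
\end{thm}

\begin{proof}
  (a) The condition is necessary by the definition of $\Delta(A)$. Conversely, suppose $\overline\rho=\overline{\pi(\sigma)}+\overline{\bpf\lambda q_A}$. Theorem~\ref{thm:values} yields a unit $w\in\Symd(\sigma)$ with $\Nrp_\sigma(w)\in\lambda F^{\times2}$. For $\sigma'=\Int(w)\circ\sigma$ we get $\overline{\pi(\sigma')}=\overline\rho$ from (D2), hence $\pi(\sigma')\simeq\rho$.

  (b) The algebra $A$ is decomposable if and only if it carries a decomposable symplectic involution, since the tensor product of the canonical involutions on three quaternion algebras is symplectic. In view of (D1), the claim is the case of~(a) where $\rho$ is hyperbolic.
\end{proof}

\begin{prop}\label{prop:nondiv}
  Theorem~\ref{thm:values} holds if $A$ is not a division algebra.
\end{prop}

\begin{proof}
  Let $u\in\Symd(\sigma)$ be a unit. By (D2) and~\eqref{eq:mult}, each of the conditions (i), (ii) holds for the pair $(\Int(u)\circ\sigma,\lambda)$ if and only if it holds for $(\sigma,\lambda\Nrp_\sigma(u))$. We are therefore free to choose the involution. Write $A=M_2(F)\otimes_FB$, where $B$ is a biquaternion algebra, let $\tau$ be a decomposable symplectic involution on $B$, and let $\sigma$ be the tensor product of the transposition and $\tau$. Then $\pi(\sigma)$ is hyperbolic. By~\cite[(16.8)]{BoI}, $q=\Nrp_\tau$ is an Albert form of $B$, so we may take $q_A=q$.

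  Assume (i). The $12$-dimensional form $\varphi=\bpf\lambda q$ is then congruent modulo $I^4_q(F)$ to a $3$-fold Pfister form $\rho$. We claim that $\varphi$ is isotropic. If $\rho$ is hyperbolic, this follows from the Hauptsatz. If not, the Hauptsatz shows that $\varphi$ is hyperbolic over the function field $F(\rho)$. An anisotropic form with this property is a multiple of $\rho$ by~\cite[Cor.~23.6]{EKM}, and the claim follows because $8$ does not divide~$12$.

  Consequently there are $w_1$, $w_2\in\Symd(\tau)$ with $q(w_1)=\lambda q(w_2)\neq0$. (If $q$ itself is isotropic, use that it represents every scalar.) The matrix $\diag(w_1,w_2)$ lies in $\Symd(\sigma)$, and its Pfaffian norm is $q(w_1)q(w_2)\in\lambda F^{\times2}$.
\end{proof}

\section{A flag variety of type $E_7$}
\label{sec:variety}

In this section and the next one, $F$ has characteristic zero. We fix an algebraic closure $\Fb$ and put $\Gamma=\Gal(\Fb/F)$. Our aim is to derive condition~(ii) of Theorem~\ref{thm:values} from the existence of a rational point on a projective homogeneous variety.

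\subsection*{The split variety}

Let $V=F^8$, with standard basis $v_1,\dots,v_8$, and let $\eps_1,\dots,\eps_8$ be the corresponding characters of the diagonal torus of $\SL_8$. For $I\subset\{1,\dots,8\}$, put $\eps_I=\sum_{i\in I}\eps_i$. We use the Weyl-invariant scalar product for which
\[
  (\eps_I,\eps_J)=\lvert I\cap J\rvert-\tfrac18\lvert I\rvert\,\lvert J\rvert.
\]

Let $G$ be the split simply connected group of type $E_7$. We recall its classical description in terms of the subsystem $A_7$. The group $G$ contains $H=\SL_8/\mu_2$, and the image $T$ of the diagonal torus is a maximal torus of $G$. The roots of $G$ are the $\eps_i-\eps_j$ with $i\neq j$ and the $\eps_I$ with $\lvert I\rvert=4$. The minuscule representation $U$ of dimension~$56$ has the weights $\pm\eps_I$ with $\lvert I\rvert=2$, and as a representation of $H$
\[
  U={\textstyle\bigwedge^2}V\oplus{\textstyle\bigwedge^2}V^*.
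\]
We view elements of $U$ as pairs $(x,y)$ of skew-symmetric $8\times8$ matrices, on which $h\in\SL_8$ acts by
\[
  h\cdot(x,y)=\bigl(hxh^t,\,(h^t)^{-1}yh^{-1}\bigr).
\]
The stabilizer $P\subset G$ of the line spanned by $v_1\wedge v_2$ is a parabolic subgroup of type~$7$. The roots of its Levi subgroup containing $T$ are those orthogonal to $\eps_{12}$, and they form a system of type $E_6$. The orbit $X\simeq G/P$ of this line is an irreducible closed subvariety of $\mathbb P(U)$ of dimension~$27$.

We need a base point of $X$ in general position with respect to $H$. Put
\[
  \omega_0=\eps_{12},\quad\omega_1=\eps_{34},\quad\omega_2=\eps_{56},\quad\omega_3=\eps_{78},
  \qquad\text{and}\qquad\beta_i=\omega_0+\omega_i\quad\text{for $i=1$, $2$, $3$.}
\]
The $\beta_i$ are pairwise orthogonal roots, and $(\omega_0,\beta_i)=1$. Choose an $F$-point $g_i\neq1$ in the root subgroup of $-\beta_i$, and define
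\[
  g=g_1g_2g_3\in G(F),\qquad (x_0,y_0)=g\cdot(v_1\wedge v_2)\in U.
\]
If $v\in U$ is a nonzero vector of weight $\omega$ with $(\omega,\beta_i)=1$, then $g_i\cdot v-v$ is a nonzero vector of weight $\omega-\beta_i$. Hence $(x_0,y_0)$ is a sum of eight nonzero weight vectors, whose weights are the $\omega_0-\sum_{i\in J}\beta_i$ for $J\subset\{1,2,3\}$. Since $\omega_0+\dots+\omega_3=0$, these weights are $\pm\omega_0,\dots,\pm\omega_3$. In other words, $x_0$ and $y_0$ are block diagonal matrices, each with four nonzero skew-symmetric $2\times2$ blocks. In particular, they are invertible.

Let $\theta$ be the symplectic involution $a\mapsto x_0a^tx_0^{-1}$ on $M_8(F)$. The stabilizer of $x_0$ in $H$ is the connected group
\[
  S=\Sp(M_8(F),\theta)/\mu_2\simeq\PGSp_8,
\]
which is the automorphism group of $(M_8(F),\theta)$. We scale the Pfaffian $\Pf$ of skew-symmetric matrices in such a way that $\Pf(x_0)=1$. The map $w\mapsto wx_0$ is then an $S$-equivariant linear bijection from $\Symd(\theta)$ to $\bigwedge^2V$, and
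\begin{equation}\label{eq:PfNrp}
  \Pf(wx_0)=\Nrp_\theta(w).
\end{equation}

\begin{lemma}\label{lem:orbit}
  The group $S$ fixes $(x_0,y_0)$. Moreover, there is an $H$-invariant bilinear form $b\colon\bigwedge^2V\times\bigwedge^2V^*\to F$ such that
  \[
    \Pf(x)=b(x,y)^2\qquad\text{for all $[x:y]\in X(\Fb)$.}
  \]
\end{lemma}

\begin{proof}
  We argue over $\Fb$. Let $X^\circ\subset X$ and $\Omega\subset\mathbb P(\bigwedge^2V)$ be the open subsets defined by $\Pf(x)\neq0$. The set $X^\circ$ contains $[x_0:y_0]$, so both are irreducible of dimension~$27$. The projection $X^\circ\to\Omega$, $[x:y]\mapsto[x]$, is $H$-equivariant, and $H$ acts transitively on $\Omega$. Thus the projection is surjective and its fibers are isomorphic to each other. By dimension count they are finite.

  Being connected, $S$ acts trivially on the fiber over $[x_0]$. So it fixes $[x_0:y_0]$, and since it fixes $x_0$ it also fixes $y_0$. The invertible matrix $x_0y_0$ therefore commutes with the symplectic group, and it is scalar by Schur's lemma. In particular $\tr(x_0y_0)\in F^\times$, and we may put
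  \[
    b(x,y)=\tr(xy)\tr(x_0y_0)^{-1}.
  \]
  The quartic form $\Pf(x)-b(x,y)^2$ on $U$ is $H$-invariant and vanishes at $(x_0,y_0)$. The $H$-orbit of $[x_0:y_0]$ maps onto $\Omega$, hence it has dimension~$27$ and is dense in $X$. Therefore the quartic form vanishes on~$X$.
\end{proof}

\subsection*{Twisted forms}

Identify $(A,\sigma)_{\Fb}$ with $(M_8(\Fb),\theta)$. There is then a cocycle $s\colon\Gamma\to S(\Fb)$ such that
\[
  A=\{a\in M_8(\Fb)\mid s_\gamma\gamma(a)s_\gamma^{-1}=a\text{ for all $\gamma\in\Gamma$}\}.
\]
Given $\lambda\in F^\times$, choose $\nu\in\Fb$ with $\nu^8=\lambda$, and view $c_\gamma=\gamma(\nu)\nu^{-1}$ as a cocycle with values in the center $\mu_8$ of $\SL_8$. Then
\[
  z_\gamma=c_\gamma s_\gamma\in H(\Fb)
\]
is a cocycle. Its class in $H^1(F,G)$ depends only on $\lambda$ and on the isomorphism class of $(A,\sigma)$, and we denote it by $\xi(\sigma,\lambda)$.

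The cocycle $z$ defines a twisted action $\gamma*v=z_\gamma\cdot\gamma(v)$ of $\Gamma$ on $U_{\Fb}$, which preserves both direct summands. Since $c_\gamma$ acts on $\bigwedge^2V_{\Fb}$ as the scalar $\gamma(\nu^2)\nu^{-2}$, we have for $w\in\Symd(\theta)_{\Fb}$
\[
  \gamma*(\nu^{-2}wx_0)=\nu^{-2}\bigl(s_\gamma\gamma(w)s_\gamma^{-1}\bigr)x_0.
\]
Together with~\eqref{eq:PfNrp}, this shows that the fixed elements of $\bigwedge^2V_{\Fb}$ are the matrices
\begin{equation}\label{eq:fixed}
  x=\nu^{-2}wx_0\quad\text{with $w\in\Symd(\sigma)$,}\qquad\text{and then}\quad\Pf(x)=\lambda^{-1}\Nrp_\sigma(w).
\end{equation}

\begin{prop}\label{prop:point}
  If the twisted variety ${}_zX$ has an $F$-point, then there exists a unit $w\in\Symd(\sigma)$ such that $\Nrp_\sigma(w)\in\lambda F^{\times2}$.
\end{prop}

\begin{proof}
  The variety ${}_zX$ is homogeneous under the connected group ${}_zG$, whose $F$-points are Zariski dense since $F$ has characteristic zero. So the $F$-points of ${}_zX$ are dense as soon as there is one. We may thus find $[x:y]\in X(\Fb)$ that is fixed under the twisted action and satisfies $\Pf(x)\neq0$. By Hilbert's Theorem~90, we may assume that the vector $(x,y)$ itself is fixed. As $b$ is $H$-invariant,
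  \[
    \gamma\bigl(b(x,y)\bigr)=b(\gamma*x,\gamma*y)=b(x,y)\qquad\text{for all $\gamma\in\Gamma$,}
  \]
  hence $b(x,y)\in F$. Write $x$ as in~\eqref{eq:fixed}. Lemma~\ref{lem:orbit} gives $\Nrp_\sigma(w)=\lambda\Pf(x)=\lambda\,b(x,y)^2$, which is nonzero.
\end{proof}

The next two lemmas serve to compute the Rost invariant of $\xi(\sigma,\lambda)$.

\begin{lemma}\label{lem:change}
  For every unit $w\in\Symd(\sigma)$, we have $\xi(\Int(w)\circ\sigma,1)=\xi(\sigma,\Nrp_\sigma(w))$.
\end{lemma}

\begin{proof}
  Take $\lambda=\Nrp_\sigma(w)$ in the construction above. By~\eqref{eq:fixed}, the matrix $x=\nu^{-2}wx_0$ is fixed under the twisted action and $\Pf(x)=1$. Write $x=hx_0h^t$ with $h\in M_8(\Fb)$; then $\det(h)=\Pf(x)=1$. The cocycle $s'_\gamma=h^{-1}z_\gamma\gamma(h)$ is cohomologous to $z$ in $H$. It fixes $x_0$, so it takes its values in $S$. The $F$-algebra with involution that it defines is $h^{-1}Ah$, with the restriction of $\theta$. Under $\Int(h)$ this is isomorphic to $A$ with the involution
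  \[
    \Int(h)\circ\theta\circ\Int(h)^{-1}=\Int\bigl(h\theta(h)\bigr)\circ\theta.
  \]
  Since $h\theta(h)=xx_0^{-1}=\nu^{-2}w$, the latter involution is $\Int(w)\circ\sigma$.
\end{proof}

\begin{lemma}\label{lem:hyp}
  If $\sigma$ is hyperbolic, then $\xi(\sigma,1)$ is trivial.
\end{lemma}

\begin{proof}
  By hypothesis, $A$ contains an idempotent $f$ with $\sigma(f)=1-f$. Over $\Fb$, such idempotents correspond to ordered pairs of complementary Lagrangian subspaces, so they are all conjugate under the symplectic group. In view of the shape of $x_0$, the matrix $\diag(1,0,1,0,1,0,1,0)$ is one of them. We choose the identification of $(A,\sigma)_{\Fb}$ with $(M_8(\Fb),\theta)$ so that $f$ is this matrix. Each $s_\gamma$ then commutes with $f$, hence with the cocharacter
  \[
    \chi\colon\mathbf G_m\to T,\qquad \chi(a)=af+a^{-1}(1-f).
  \]
  This cocharacter is twice the coroot of $\eps_{1357}$. The root $\eps_{1357}$ is orthogonal to $\omega_0,\dots,\omega_3$, hence to the $\beta_i$, so $g$ also commutes with $\chi$. By Lemma~\ref{lem:orbit}, $s_\gamma$ fixes $g\cdot(v_1\wedge v_2)$. Therefore the cocycle $g^{-1}s_\gamma g$, which represents $\xi(\sigma,1)$, takes its values in the centralizer $N$ of $\chi$ in $P$. It suffices to see that $H^1(F,N)$ is trivial.

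  The group $N$ is the semidirect product of a unipotent group and of the split Levi subgroup $C\supset T$ of $G$ whose roots are those orthogonal to $\eps_{12}$ and $\eps_{1357}$. They form the orthogonal complement of a root in $E_6$, which is a system of type $A_5$. As $G$ is simply connected, the derived group of $C$ is $\SL_6$, and $C/\SL_6$ is a split torus. Unipotent groups in characteristic zero, $\SL_6$ and split tori have trivial $H^1$, hence so does $N$.
\end{proof}

\section{The Rost invariant}
\label{sec:rost}

We keep the notation of Section~\ref{sec:variety}. By the Merkurjev--Suslin theorem, $H^3(F,\mu_2)$ is the $2$-torsion subgroup of $H^3(F,\QZ)$. The Arason invariant $e_3\colon\overline I^3_q(F)\to H^3(F,\mu_2)$ takes symbols to symbols $(a_1)\cup(a_2)\cup(a_3)$, and it takes $\overline{\bpf\lambda q_A}$ to $(\lambda)\cup[A]$.

Every absolutely almost simple simply connected group $G'$ has a Rost invariant $r_{G'}\colon H^1(F,G')\to H^3(F,\QZ)$, which commutes with scalar extension and vanishes on the trivial class. We use the following standard facts.
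\begin{enumerate}
\item[(R1)] If $s$ is a cocycle in $G'$ and $c$ is a cocycle in the twisted group ${}_sG'$, then $r_{G'}([cs])=r_{{}_sG'}([c])+r_{G'}([s])$, see~\cite[Lemme~7]{Gille}.
\item[(R2)] Under a homomorphism $G'\to G''$, the invariant $r_{G''}$ pulls back to $n\,r_{G'}$, where $n$ is the Rost multiplier. If the groups are simply laced and coroots are mapped to coroots over $\Fb$, then $n=1$, see~\cite[Part~2, \S\S7 and~9]{GMS}.
\item[(R3)] If $2[A]=0$, the Rost invariant of $\SL_1(A)$ maps the class of $\lambda$ in $H^1(F,\SL_1(A))=F^\times/\Nrd(A^\times)$ to $(\lambda)\cup[A]$, see~\cite[Part~2, \S11]{GMS} and~\cite[\S31.B]{BoI}.
\end{enumerate}

\begin{prop}\label{prop:rost}
  For every $\lambda\in F^\times$,
  \[
    r_G\bigl(\xi(\sigma,\lambda)\bigr)=e_3\bigl(\pi(\sigma)\bigr)+(\lambda)\cup[A].
  \]
\end{prop}

\begin{proof}
  Twisting $\SL_8\to G$ by $s$ gives a homomorphism $\SL_1(A)\to{}_sG$, whose Rost multiplier is~$1$. The scalar $\nu\in A_{\Fb}$ has reduced norm $\lambda$, so the cocycle $c$ represents the class of $\lambda$ in $H^1(F,\SL_1(A))$. From (R1)--(R3) we obtain
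  \begin{equation}\label{eq:twist}
    r_G\bigl(\xi(\sigma,\lambda)\bigr)=r_G\bigl(\xi(\sigma,1)\bigr)+(\lambda)\cup[A].
  \end{equation}
  It remains to prove the vanishing of
  \[
    d=r_G\bigl(\xi(\sigma,1)\bigr)-e_3\bigl(\pi(\sigma)\bigr)\in H^3(F,\QZ).
  \]
  When $\sigma$ is replaced by $\Int(w)\circ\sigma$, both terms change by $(\Nrp_\sigma(w))\cup[A]$. For the first term this follows from Lemma~\ref{lem:change} and~\eqref{eq:twist}, and for the second from (D2). Hence $d$ depends only on $A$.

  Suppose that $A=M_2(F)\otimes_FB$ is not a division algebra. Take for $\sigma$ the tensor product of a hyperbolic orthogonal involution on $M_2(F)$ and a decomposable symplectic involution on $B$. Then $\sigma$ is both hyperbolic and decomposable, so $d=0$ by Lemma~\ref{lem:hyp} and (D1).

  The general case follows by index reduction, in the manner of~\cite[\S2]{GPT} and~\cite[Th.~1.2]{QT}. Let $q$ be an anisotropic Albert form. By restriction and corestriction from a quadratic extension over which $q$ is isotropic, the kernel of
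  \[
    H^3(F,\QZ)\to H^3(F(q),\QZ)
  \]
  is killed by~$2$, so it lies in $H^3(F,\mu_2)$. Since $q$ has dimension~$6$ and is not a Pfister neighbor, this kernel is zero by~\cite[Satz~5.6]{Arason}. Now write $[A]$ as a sum of $n$ classes of quaternion algebras, with $n$ minimal. If $n\geq3$, an Albert form $q$ of the product of two of these algebras is anisotropic, and $n$ decreases over $F(q)$. After finitely many such steps, we reach an extension $F'$ of $F$ such that $A_{F'}$ is not a division algebra and $H^3(F,\QZ)\to H^3(F',\QZ)$ is injective. Then $d_{F'}=0$, hence $d=0$.
\end{proof}

The last ingredient is the following part of a conjecture of Rost, proved by Garibaldi--Petrov--Semenov.

\begin{thm}[{\cite[Th.~10.10]{GPS}}]\label{thm:GPS}
  Let $z$ be a cocycle with values in the split simply connected group $G$ of type $E_7$. If $r_G([z])$ is a symbol in $H^3(F,\mu_2)$, then the variety ${}_zX$ of parabolic subgroups of type~$7$ of ${}_zG$ has an $F$-point.
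\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:values} in characteristic zero]
  If (i) holds, then the Rost invariant of $\xi(\sigma,\lambda)$ is a symbol by Proposition~\ref{prop:rost}. Theorem~\ref{thm:GPS} provides an $F$-point on ${}_zX$, and Proposition~\ref{prop:point} gives~(ii).
\end{proof}

\begin{remark}
  Theorem~\ref{thm:main}(b) uses only the case where the symbol is zero, and the reduction in the next section preserves this case. When $r_G([z])=0$, the class $[z]$ is trivial by~\cite{Gar} or~\cite{Ch}, so that ${}_zX\simeq X$. The decomposability criterion is thus independent of Theorem~\ref{thm:GPS}.
\end{remark}

\section{Lifting to characteristic zero}
\label{sec:lift}

We now assume that $F$ has positive characteristic. In view of Proposition~\ref{prop:nondiv}, we also assume that $A$ is a division algebra. By Cohen's theorem, $F$ is the residue field of a complete discrete valuation ring $R$ whose field of fractions $E$ has characteristic zero.

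For every smooth affine group scheme over $R$, reduction is a bijection from isomorphism classes of torsors over $R$ to isomorphism classes of torsors over $F$, see~\cite[Exp.~XXIV, Prop.~8.1]{SGA3}. We apply this to three families of groups.

The groups $\mathbf{PGL}_n$ give the isomorphism $\Br(R)\simeq\Br(F)$.

The group $\PGSp_8$ gives an Azumaya $R$-algebra with involution $(\cA,\widetilde\sigma)$ that reduces to $(A,\sigma)$ and is \'etale-locally the matrix algebra with its standard symplectic involution. The module $\cS=\{a+\widetilde\sigma(a)\mid a\in\cA\}$ is a direct summand of $\cA$, with
\[
  \cS\otimes_RF=\Symd(\sigma)\qquad\text{and}\qquad\cS\otimes_RE=\Symd(\widetilde\sigma_E).
\]
The Pfaffian norm and the Pfaffian characteristic polynomial are defined on $\cS$, with coefficients in $R$, and they commute with these two base changes. All of this is clear in the split case, where $\cS$ is identified with the module of alternating matrices, and follows in general by descent.

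The split orthogonal groups $\mathbf O_{2n}$ show that each nonsingular quadratic form of even dimension over $F$ lifts to $R$, uniquely up to isometry. Extending the lift to $E$, we get a group homomorphism
\[
  j\colon I_q(F)\to I_q(E).
\]
If $\widetilde a\in R^\times$ has residue $a$, then $j(\bil a\varphi)=\bil{\widetilde a}j(\varphi)$. The norm form of a quadratic \'etale algebra lifts to the norm form of its lift. Hence $j$ takes $n$-fold Pfister forms to $n$-fold Pfister forms, and $j(I^n_q(F))\subset I^n_q(E)$.

Finally, write $[A]$ as a sum of classes of quaternion algebras $Q_i$, and take for $q_A$ the sum of their norm forms. The classes of the lifts of the $Q_i$ add up to $[\cA]$ in $\Br(R)$, and their norm forms lift those of the $Q_i$. So we may take
\begin{equation}\label{eq:liftq}
  q_{\cA_E}=j(q_A).
\end{equation}

\begin{lemma}\label{lem:liftpi}
  We have $j(\pi(\sigma))=\pi(\widetilde\sigma_E)$.
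\end{lemma}

\begin{proof}
  Let $L$, $\alpha$, $K$ and $W$ be as in the definition of $\pi(\sigma)$. Since $A$ is a division algebra, $L$ is a field. Write $L=F(\ell_0)$ and lift $\ell_0$ to $\widetilde\ell_0\in\cS$. The element $\widetilde\ell_0$ is a root of its Pfaffian characteristic polynomial, which is monic of degree~$4$ and reduces to the minimal polynomial of $\ell_0$. Hence $\cL=R[\widetilde\ell_0]$ is the valuation ring of an unramified extension $\cL_E$ of $E$ with residue field $L$. This extension is Galois with the same group as $L/F$, and it is contained in $\Symd(\widetilde\sigma_E)$.

  Left and right multiplication make $\cA$ a module over $\cL\otimes_R\cL$, which is a product of copies of $\cL$ indexed by $\Gal(L/F)$. Therefore
  \[
    \cA=\bigoplus_{\beta\in\Gal(L/F)}\cA_\beta,\qquad\text{where}\quad
    \cA_\beta=\{a\in\cA\mid a\ell=\beta(\ell)a\text{ for all $\ell\in\cL$}\},
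  \]
  and this decomposition induces the analogous decompositions of $A$ and $\cA_E$. Each $\cA_\beta$ is stable under $\widetilde\sigma$, because $\widetilde\sigma$ is the identity on $\cL$ and $\beta^2=1$. It follows that $\cS$ is the direct sum of the modules $\cS\cap\cA_\beta$. Putting $\cW=\cS\cap\cA_\alpha$, we conclude that $\cW\otimes_RF=W$, and that $\cW\otimes_RE$ is the space attached in the same way to $\widetilde\sigma_E$, $\cL_E$ and $\alpha$.

  Let $\cK\subset\cL$ be the subring fixed under $\alpha$, and let $\widetilde t\colon\cK\to R$ be a surjective linear form with kernel $R$. For $w\in\cW$, the element $w^2$ lies in $\cK_E$ and is integral over $R$, so it lies in $\cK$. Thus $w\mapsto\widetilde t(w^2)$ is a quadratic form over $R$. Its reduction and its extension to $E$ are both of the form~\eqref{eq:defpi}. The reduction is similar to $\pi(\sigma)$, hence nonsingular, and the extension to $E$ is similar to $\pi(\widetilde\sigma_E)$. Therefore the Pfister forms $j(\pi(\sigma))$ and $\pi(\widetilde\sigma_E)$ are similar, and so they are isometric.
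\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}, completed]
  Assume (i), so that
  \[
    \pi(\sigma)+\bpf\lambda q_A\equiv\rho\bmod I^4_q(F)
  \]
  for some $3$-fold Pfister form $\rho$. Lift $\lambda$ to $\widetilde\lambda\in R^\times$ and apply $j$. By~\eqref{eq:liftq} and Lemma~\ref{lem:liftpi},
  \[
    \pi(\widetilde\sigma_E)+\bpf{\widetilde\lambda}q_{\cA_E}\equiv j(\rho)\bmod I^4_q(E),
  \]
  and $j(\rho)$ is a $3$-fold Pfister form. Since the theorem holds over $E$, there exist $w\in\cS\otimes_RE$ and $y\in E^\times$ such that
  \[
    \Nrp_{\widetilde\sigma_E}(w)=\widetilde\lambda y^2.
  \]
  Multiplying $w$ by a scalar multiplies its Pfaffian norm by a fourth power. We may therefore assume that $w$ lies in $\cS$ and has a nonzero residue $\overline w\in\Symd(\sigma)$. As $A$ is a division algebra, $\Nrp_\sigma(\overline w)\neq0$. Hence $y$ is a unit of $R$, and by reduction $\Nrp_\sigma(\overline w)=\lambda\overline y^2\in\lambda F^{\times2}$.
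\end{proof}

\section{Odd degree descent and Chow groups}
\label{sec:appl}

The field $F$ is arbitrary again. We identify $\overline I^3_q(F)$ with the $2$-torsion subgroup of $H^3(F,\QZ)$, by the theorem of Merkurjev--Suslin and Rost in characteristic different from~$2$ and by that of Kato~\cite{Kato} in characteristic~$2$ (see~\cite[\S16]{EKM} and~\cite[Part~2, App.~A]{GMS}). The class $\overline{\bpf\lambda q_A}$ then becomes $(\lambda)\cup[A]$.

For decompositions adapted to a given quadratic subfield, descent from extensions of odd degree was proved by Barry~\cite[\S4]{Barry} in characteristic different from~$2$. Theorem~\ref{thm:main} removes the reference to a subfield.

\begin{thm}\label{thm:odd}
  Let $F'/F$ be a field extension of odd degree. If $A_{F'}$ is decomposable, then so is $A$. More generally, let $\rho$ be a $3$-fold Pfister form over $F$. If $\rho_{F'}$ is the discriminant Pfister form of a symplectic involution on $A_{F'}$, then $\rho$ is the discriminant Pfister form of a symplectic involution on $A$.
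\end{thm}

\begin{proof}
  By (D2) we have $\bigl(\overline\rho+\overline{\pi(\sigma)}\bigr)_{F'}=(\lambda)\cup[A_{F'}]$ for some $\lambda\in F'^\times$. Take the corestriction. Since $[F':F]$ is odd, the projection formula gives
  \[
    \overline\rho+\overline{\pi(\sigma)}=(N_{F'/F}(\lambda))\cup[A],
  \]
  and Theorem~\ref{thm:main}(a) applies. By (D1), the first assertion is the case where $\rho$ is hyperbolic.
\end{proof}

Now let $Y$ be the Severi--Brauer variety of $A$. A theorem of Peyre~\cite{Peyre} provides an exact sequence
\begin{equation}\label{eq:peyre}
  F^\times\xrightarrow{\cup[A]}\ker\bigl(H^3(F,\QZ)\to H^3(F(Y),\QZ)\bigr)\to\CH^2(Y)_{\mathrm{tors}}\to0.
\end{equation}
It has been applied to related invariants in~\cite{Barry} and, in characteristic~$2$, in~\cite{LL}. Every symplectic involution on the split algebra $A_{F(Y)}$ is decomposable, so $\overline{\pi(\sigma)}$ belongs to the middle group. We may thus regard $\Delta(A)$ as an element of $\CH^2(Y)_{\mathrm{tors}}$.

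\begin{thm}\label{thm:chow}
  The group $\CH^2(Y)_{\mathrm{tors}}$ is generated by $\Delta(A)$. It is trivial if $A$ is decomposable, and it has order~$2$ if $A$ is indecomposable.
\end{thm}

\begin{proof}
  Karpenko~\cite[Prop.~5.1 and~5.3]{Karp} has shown that this group has order at most~$2$, and that it is trivial when $A$ is decomposable. If $A$ is indecomposable, then $\Delta(A)\neq0$ by Theorem~\ref{thm:main}(b), and its image in $\CH^2(Y)_{\mathrm{tors}}$ is nonzero by the exactness of~\eqref{eq:peyre}.
\end{proof}

In particular, the indecomposable algebras of~\cite{ART} and~\cite{Rowen} have nonzero $\Delta$-invariant and torsion in $\CH^2$ over their own center, without the adjunction of a variable required in~\cite[Th.~5.1]{QT}. Also, in characteristic different from~$2$, Barry proved that an algebra with $\CH^2(Y)_{\mathrm{tors}}\neq0$ stays indecomposable over some extension of $2$-cohomological dimension~$3$, see~\cite[Th.~1.3]{Barry}. By Theorem~\ref{thm:chow}, his conclusion holds for every indecomposable algebra of degree~$8$ and exponent~$2$ over such a field.

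\end{document}
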